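\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\kf{\mathfrak k}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\TT{\mathbb T}
\def\D{\mathcal D}
\def\G{\mathcal G}
\def\T{\mathcal T}
\def\U{\mathcal U}
\def\p{\partial}
\def\tr{\operatorname{tr}}

\begin{document}

\title[The ultraviolet limit of Yang-Mills theory]{The ultraviolet limit of four dimensional lattice Yang-Mills theory for large gauge groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 81T13, 81T08; Secondary 81T17, 81T25, 58E15.}
\keywords{Yang-Mills, regularized Wilson loops, continuum limit, asymptotic freedom.}
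\maketitle

\begin{abstract}
Wilson's lattice gauge theory on a four dimensional torus of any fixed size is shown to have nontrivial subsequential continuum limits, when the gauge group is $SU(N)$ with $N$ large but fixed. The Wilson loops are regularized by a local, gauge covariant averaging. The bare coupling follows the one-loop law of asymptotic freedom. The limits are reflection positive, and their plaquette action at a small distance $\ell$ is almost surely of order $1/\log(1/\ell)$.
\end{abstract}

\tableofcontents

\section{Introduction}

The connections that occur in a quantized Yang-Mills theory are too rough to have holonomies. Wilson loop functions must therefore be regularized before a continuum limit can be taken. Charalambous and Gross \cite{CG1,CG2} asked two things of such a regularization: it should be gauge invariant, and it should see the field only near the loop. They proposed to obtain both from the Yang-Mills heat equation in a bounded region, noting that the lattice had not led to a continuum limit. Behind their program lies the question whether regularized Wilson loops of the four dimensional quantum field exist at all.

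The heat flow has since been extended to data in $H_{1/2}$ by Gross \cite{Gr}, to the three dimensional free field by Cao and Chatterjee \cite{CC} and by Chandra, Chevyrev, Hairer and Shen \cite{CCHS}, and to all subcritical Gaussian data by Chevyrev and Mirsajjadi \cite{CM}. Bringmann, Cao, Hairer and Zhao \cite{BCHZ} use it to construct the Yang-Mills-Higgs measure in two dimensions. All of this stops short of the regularity of the four dimensional field.

In four dimensions the deepest results are those of Balaban \cite{B1,B2,B3,B4}, who developed a renormalization group for the lattice theory and obtained ultraviolet stability bounds for its effective densities. Magnen, Rivasseau and S\'en\'eor \cite{MRS} outlined a construction with an infrared cutoff in a fixed gauge. Limits of gauge invariant expectations were left open, even on a torus; see Jaffe and Witten \cite{JW}. A full construction with a mass gap is claimed in the preprint \cite{FS}. We have not verified that claim and make no use of it.

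We are going to construct nontrivial subsequential continuum limits of Wilson's measure on a four dimensional torus of arbitrary size, for $SU(N)$ with any fixed $N\ge N_0$. The precise statement is Theorem \ref{main}. We regularize the loops by block averaging rather than by the heat flow. This has both of the properties asked for above.

The role of $N$ is the following. In the Hilbert-Schmidt norm, the deterministic estimates for one renormalization step do not depend on $N$. One therefore expects a large field at scale $\ell$ to have probability at most $e^{-c\beta(\ell)}$, with $c$ independent of $N$. But the running inverse coupling $\beta(\ell)$ is about $(11N/24\pi^2)\log(1/\ell)$. For large $N$ this probability is a high power of $\ell$, and so with high probability there is no large field anywhere on the torus at any small scale. For the same reason an effective action needs to be known only up to an error $e^{-c\beta}$ per site. This lets us replace cluster expansions by a contraction argument for a Langevin equation (Section \ref{secEA}). The running of the coupling is computed in Section \ref{secAF}.

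The expected bound on large fields is not perturbative. A weak self-dual field, spread over a large region, is stable under small changes and becomes large after a few averaging steps. In Section \ref{secLF} we exclude such fields by a surgery which is allowed to change the topological charge.

The block averages and the expansion around constrained minimizers are Balaban's, and the linear theory in Section \ref{seclin} is a variant of \cite{B1,GK}. Representing a convex Gibbs measure by its Langevin dynamics is a standard device; see \cite{FuS}. The coefficient $11/3$ is due to Gross, Wilczek and Politzer \cite{GW,Po}, and our computation of it follows the physical picture of \cite{Ni}. The surgery is modeled on the interior energy bound of Hardt, Kinderlehrer and Lin \cite{HKL} for minimizing maps.

\section{Regularized Wilson loops}\label{secW}

\begin{notation}
Let $K=SU(N)$, with Lie algebra $\kf$ of dimension $d=N^2-1$. For a complex matrix put $|X|^2=2\tr X^*X$. This norm is unitarily invariant and submultiplicative. Hence the usual estimates for $\exp$, $\log$ and the Campbell-Hausdorff series near the identity hold with constants independent of $N$.

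A gauge field $U$ assigns an element $U_e\in K$ to each oriented edge of $\Z^4$, the reversed edge receiving the inverse. Write $U(\Gamma)$ for the holonomy along a path, and $U_p$ for the holonomy around a plaquette. Fields on a discrete torus $\TT$ are regarded as periodic fields on $\Z^4$. Wilson's measure on $\TT$ is
\begin{equation}\label{wilson}
\mu_\beta(dU)\propto e^{-\beta S(U)}\prod_e dU_e,\qquad S(U)=\sum_p 2\operatorname{Re}\tr(1-U_p).
\end{equation}
Thus $\beta=g^{-2}$ in the usual normalization. Put
\[
b=\frac{11N}{24\pi^2}.
\]
\end{notation}

\begin{definition}[Block averages]
Let $L$ be an odd integer, and let $\mathcal B(y)$ be the cube of $L^4$ sites centered at $Ly$. A \emph{staircase} is a shortest lattice path which uses the coordinate directions one after another, in one of the $24$ orders. Fix an edge $(y,y+e_\mu)$. For each $x\in\mathcal B(y)$ and each order, let $\Gamma$ run along the staircase from $Ly$ to $x$, then straight to $x+Le_\mu$, and then back along the translated staircase to $L(y+e_\mu)$. Let $\Gamma_0$ be the straight path with the same endpoints. If $U(\Gamma)U(\Gamma_0)^{-1}=\exp X_\Gamma$ with $X_\Gamma\in\kf$ and $|X_\Gamma|<1$ for all these $\Gamma$, define
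\[
(QU)_{y,y+e_\mu}=\exp\big(\text{mean of the }X_\Gamma\big)\,U(\Gamma_0).
\]
Otherwise define it to be $U(\Gamma_0)$.
\end{definition}

The map $Q$ commutes with gauge transformations and with the symmetries of the coarse lattice. Suppose that $U$ has law $\mu_\beta$ on the torus with $ML^n$ sites per side. We regard this torus as having side $M$ and lattice spacing $\varepsilon=L^{-n}$. Then
\[
V^{(j)}=Q^{n-j}U
\]
is a gauge field on the lattice of spacing $L^{-j}$. The functions $\tr V^{(j)}(\Gamma)$, for closed paths $\Gamma$, are our regularized Wilson loops. They are gauge invariant, and depend on $U$ only within a distance $O(L^{-j})$ of $\Gamma$.

\begin{theorem}\label{main}
There are absolute constants $L$ and $N_0$ with the following property. For each $N\ge N_0$ there is a lattice spacing $\varepsilon(\beta)=L^{-n(\beta)}$, satisfying
\begin{equation}\label{bare}
\beta=\frac{11N}{24\pi^2}\log\frac1\varepsilon+O\Big(\sqrt{\log(1/\varepsilon)}\Big)\qquad\text{as }\beta\to\infty,
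\end{equation}
such that for every even $M$, every sequence $\beta\to\infty$ has a subsequence along which the law of each $V^{(j)}$ converges in total variation. The limits define a random sequence $(V^{(j)})_{j\ge0}$ with $V^{(j)}=QV^{(j+1)}$. Moreover:

a) Its law is invariant under gauge transformations and under the symmetries of the unit lattice. It is reflection positive, on gauge invariant functions, for the planes midway between the sites of the unit lattice.

b) Let $\mathcal S_j$ be the mean of $2\operatorname{Re}\tr(1-V^{(j)}_p)$ over all plaquettes of the lattice of spacing $L^{-j}$. There are constants $0<c_N<C_N$ such that, almost surely,
\begin{equation}\label{running}
\frac{c_N}{j}\le\mathcal S_j\le\frac{C_N}{j}\qquad\text{for all sufficiently large }j.
\end{equation}
\end{theorem}

\begin{remark}
Weak subsequential limits exist for any choice of $\varepsilon(\beta)$, by compactness. The content of the theorem is that these limits are not degenerate. For independent Haar distributed edges, or for a free field of fixed coupling, $\mathcal S_j$ would stay away from zero. For a flat or smooth connection it would be $O(L^{-4j})$. The law \eqref{running} is the one predicted by asymptotic freedom. Theorem \ref{thmTV} says more: at each small scale the law of $V^{(j)}$ is close in total variation to a Gibbs measure with a quasi-local analytic action and a running coupling.

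We do not prove uniqueness of the limit, rotation invariance, an infinite volume limit or a mass gap. We have not computed $N_0$, and the theorem does not cover $SU(2)$ or $SU(3)$.
\end{remark}

\begin{notation}[Constants]
The letters $C,c$ denote positive constants independent of $N$, of $\beta$, of the torus and of the number of averaging steps. Constants $C_N,c_N$ may depend also on $N$. In Section \ref{secEA} we fix parameters $L$, $\kappa$, $J$ and $\eta$, in this order and independently of $N$, and we put
\[
\delta=\eta^4.
\]
In that section $C$ does not depend on $J$ or $\eta$, while $C_J$ may depend on $J$. The constants $C_0,c_0,\kappa_0$ depend on no parameter at all. The constants $C_N$, and the rate $c$ in bounds of the form $e^{-c\beta}$, may depend on all the parameters.
\end{notation}

\section{Effective actions}\label{secEA}

\subsection{The linear theory}\label{seclin}

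In this subsection forms are real valued. Let $\Lambda=L^k$. For a 1-form $A$, let $(Q^\natural A)_{y,y+e_\mu}$ be the mean, over the cube of $\Lambda^4$ sites $x$ centered at $\Lambda y$, of the sum of $A$ along $[x,x+\Lambda e_\mu]$. This operator takes gradients to gradients. Modulo gradients it is the derivative of $Q^k$ at $U=1$. Jensen's inequality gives
\begin{equation}\label{jensen}
\|Q^\natural A\|_2\le\Lambda^{-1}\|A\|_2,\qquad \|dQ^\natural A\|_2\le\|dA\|_2 .
\end{equation}

\begin{lemma}\label{lemlin}
For a coarse 1-form $B$ let $f_\Lambda[B]=dA$, where $A$ minimizes $\|dA\|_2$ subject to $Q^\natural A-B$ being a gradient. Then $f_\Lambda[B](p)=\sum_e\phi(p,e)B_e$, where
\begin{align*}
|\phi(p,e)|&\le C_0\Lambda^{-2}e^{-\kappa_0|p/\Lambda-e|},\\
|\phi(p,e)-\phi(p',e)|&\le C_0\Lambda^{-2}\big(|p-p'|/\Lambda\big)^{1/2}e^{-\kappa_0|p/\Lambda-e|}
\end{align*}
for parallel plaquettes with $|p-p'|\le\Lambda$. The map $f_\Lambda$ kills gradients. If $dB$ is constant then $f_\Lambda[B]=\Lambda^{-2}dB$.
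\end{lemma}

\begin{proof}
A gauge transformation makes $d^*A=0$, so we may minimize $\|dA\|_2^2+\|d^*A\|_2^2$ instead. Measure lengths in coarse units, place forms at midpoints, and take Fourier transforms. A coarse momentum $P\in[-\pi,\pi]^4$ is coupled to the fine momenta $\xi=P+2\pi l$ with $|l_\nu|<\Lambda/2$. Put
\begin{gather*}
\p_\mu=2\Lambda\sin(\xi_\mu/2\Lambda),\qquad \Delta=\sum\p_\mu^2,\qquad D_\mu=2\sin(P_\mu/2),\\
w=\prod_\nu \frac{2\sin(\xi_\nu/2)}{\p_\nu},\qquad u_\mu=\frac{wD_\mu}{\p_\mu}.
\end{gather*}
The constraint is $\sum_l u_\mu\hat A_\mu=\hat B_\mu-D_\mu\chi$ with $\chi$ free. The minimizer is $\hat A_\mu=u_\mu\lambda_\mu/\Delta$, with $\sum D_\mu\lambda_\mu=0$. Let $r_\mu=\sum_{l\ne0}u_\mu^2/\Delta$. Evaluating the other symbols at $l=0$, put
\[
\psi_\mu=u_\mu^2+\Delta r_\mu,\qquad
\vartheta=\Delta^{-1}\sum_\nu \frac{D_\nu^2}{\psi_\nu}=w^{-2}-\sum_\nu\frac{D_\nu^2r_\nu}{u_\nu^2\psi_\nu}.
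\]
Solving the linear equations gives
\[
\lambda_\mu=\frac{\Delta\hat B_\mu}{\psi_\mu}-\frac{D_\mu}{\psi_\mu\vartheta}\sum_\nu\frac{D_\nu\hat B_\nu}{\psi_\nu}.
\]
The functions $u_\mu|_{l=0}$, $\psi_\mu$ and $\vartheta$ are bounded below on the real cube. So, by the second formula for $\vartheta$, they and their reciprocals are holomorphic and bounded on a complex neighborhood of the cube which does not depend on $\Lambda$.

For $l\ne0$ the multiplier that gives $\widehat{dA}$ is therefore holomorphic there, and is $O\big(|l|^{-1}\prod_\nu(1+|l_\nu|)^{-1}\big)$. This is summable even after multiplication by $|l|^{1/2}$. For $l=0$ the constraint gives
\[
\hat A_\mu=u_\mu^{-1}\Big(\hat B_\mu-\sum_{l\ne0}u_\mu\hat A_\mu\Big)-\p_\mu\chi/w,
\]
and the last term is a gradient. The sum over $l$ is periodic in $P$, so shifting the contour proves both bounds. The last assertion holds because $\lambda=O(|P|^2)\hat B$ and $u_\mu|_{l=0}=1+O(|P|^2)$.
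\end{proof}

\subsection{Densities}

\begin{notation}\label{notdens}
Let $\D$ be the set of gauge fields such that $U_p=\exp F_p$, with $F_p\in\kf$ and $|F_p|<\delta$, for every plaquette. Cubes are taken in the sup norm.

A \emph{density} is a family $(\sigma_x)_{x\in\Z^4}$ of gauge invariant functions on $\D$ which is covariant under translations and under the point group of the lattice, and vanishes at $U=1$. We require that for each $U\in\D$ the function $B\mapsto\sigma_x(e^BU)$ extend holomorphically to complex 1-forms with $\sup|B_e|<\delta$.

We say that $\sigma$ has \emph{size $s$ at rate $\kappa$} if these extensions are bounded by $s$, and change by at most $se^{-\kappa r}$ when $(U,B)$ is replaced by any pair that agrees with it on the cube of radius $r$ about $x$. The least such $s$ is $\|\sigma\|$. The two fields compared here may lie in different components of $\D$. We use the same words for gauge covariant functions, and for functions of additional variables.
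\end{notation}

By Cauchy's estimate, a derivative with respect to a variable at distance $r$ gains a factor $e^{-\kappa r}$. There is also an interpolation rule:
\begin{equation}\label{interp}
\begin{gathered}
\text{if $|\sigma|\le s$ and $\sigma$ has size $s'\ge s$ at rate $m\kappa$,}\\
\text{then it has size $2s^{1-1/m}s'^{\,1/m}$ at rate $\kappa$.}
\end{gathered}
\end{equation}

Pull $U$ back by the nearest point projection of $\Z^4$ onto the cube of radius $r$ about $x$. The resulting field is again in $\D$, since each of its plaquettes is trivial or is a plaquette of $U$. Evaluating $\sigma_x$ on these fields and taking successive differences gives
\begin{equation}\label{balls}
\sigma_x=\sum_{r\ge1}\sigma_{x,r},\qquad|\sigma_{x,r}|\le C\|\sigma\|e^{-\kappa r},
\end{equation}
where $\sigma_{x,r}$ depends only on the cube of radius $r$. By $\operatorname{Ad}$ invariance, $\sigma_{x,r}$ has no linear term at $U=1$. Passing to the axial gauge about $x$ and using Cauchy's estimate, we find for $U\in\D$ that
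\begin{equation}\label{quadr}
|\sigma_{x,r}(U)|\le C\|\sigma\|\delta^{-2}r^2e^{-\kappa r}\max_{|p-x|\le r}|F_p|^2 .
\end{equation}

Evaluate the quadratic Taylor term of $\sigma_x$ at $U=1$ on a 1-form whose exterior derivative is a constant 2-form $G$. By symmetry the result is
\[
\mathfrak m(\sigma)\cdot\tfrac12\sum_{\mu<\nu}|G_{\mu\nu}|^2
\]
for a number $\mathfrak m(\sigma)$, the \emph{marginal coefficient}. We have $|\mathfrak m(\sigma)|\le C\delta^{-2}\|\sigma\|$.

\begin{notation}[Covariant versions]
Let $F^x$ be the 2-form whose value at $p$ is $F_p$, transported to $x$ along a staircase. Let $A^x$ be obtained from $F^x$ by the linear formula which recovers a 1-form in the axial gauge about $x$ from its exterior derivative. Suppose that $T$ is a linear functional of 1-forms which kills gradients and whose kernel decays at rate $\kappa_0$ away from $x$. We call $T(A^x)$ its \emph{covariant version}. It is gauge covariant and holomorphic, and has size $C\delta$ at rate $\kappa_0/2$.
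\end{notation}

The following observation will be called \emph{linearization}. Put $U\in\D$ in the axial gauge about $x$. At distance $r\le\delta^{-1/4}$ the edge variables of $e^BU$ are $e^{A}$ with $A=O(\delta(1+r))$. By the Campbell-Hausdorff formula, $A^x$ differs from $A$ by a gradient plus $O(\delta^2(1+r)^{C_0})$. Larger distances contribute $O(\exp(-c\delta^{-1/4}))$. So a quantity built from covariant versions, by local analytic operations and exponentially weighted sums, equals its lowest order Taylor term in $A$ up to an error smaller by a factor $C\delta$. By \eqref{interp}, this error is smaller \emph{in size}, at a rate $c_0$, by the factor $C\delta^{1/2}=C\eta^2$. The rate $\kappa$ will be much smaller than $c_0$.

Define the density $q_k$ by averaging over the point group the expression
\[
\tfrac12\sum_p\theta_x(p)\,\big|f_{L^k}[A^x](p)\big|^2 .
\]
Here $\theta_x(p)$ is the fraction of the corners of $p$ that lie in the cube of $L^{4k}$ sites centered at $L^kx$. Lemma \ref{lemlin} gives $\|q_k\|\le C\delta^2$ and $\mathfrak m(q_k)=1$. Also $q_k\ge0$ on $\D$.

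\subsection{The fibers of the averaging map}

In each block fix the tree formed by the staircases of order $1,2,3,4$ that start at the center. There is exactly one gauge transformation, equal to $1$ at the centers, which makes $U=1$ on these trees. Let $U\in\D$ and $V=QU$. Then $U_e=\exp\alpha_e$ on edges inside blocks, and $U_e=\exp(\alpha_e)V_{y,y+e_\mu}$ on edges from $\mathcal B(y)$ to $\mathcal B(y+e_\mu)$, where $|\alpha_e|\le C\delta$. We assign these edges to $y$.

To first order, the equation $QU=V$ gives one linear relation for each face between two blocks. In it the central edge of that face has coefficient $L^{-3}$, and no edge of another face occurs. By the implicit function theorem, the central values of $\alpha$ are local analytic functions of $V$ and of the remaining values. We take the latter as coordinates on the fiber. After the gauge variables are integrated out, Haar measure becomes $\prod_y j_y(V,\alpha)\,d\alpha\,dV$. Each $\log j_y$ is local, holomorphic and bounded by $C_N$.

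In the linear theory, the minimizer of $\sum_xq_{k,x}$ on the fiber over $B$ is the $L^k$-average of the minimizer in Lemma \ref{lemlin} with $\Lambda=L^{k+1}$. Its coordinates are linear functionals of $B$ which kill gradients. Let $\alpha^0(V)$ be their covariant versions. Let $U(V,a)$ be the field over $V$ with coordinates $\alpha^0(V)+a$, and define
\[
(\T\sigma)_y(V)=\sum_{x\in\mathcal B(y)}\sigma_x(U(V,0)),
\]
averaged over the point group.

Let $h$ be the Hessian in $a$ of $\sum_xq_{k,x}$ at $V=1$, $a=0$. It is a convolution operator on the coarse lattice with an exponentially decaying, matrix valued kernel. On the linearized fiber, $\|a\|_2\le C\|dA\|_2$, because of the tree gauge and the constraint. So \eqref{jensen} gives $h\ge c$, uniformly in $k$. Let $h^V$ be obtained by inserting into the kernel $h(y,y')$ the parallel transport of $V\in\D$ along a staircase.

\begin{lemma}\label{lemfiber}
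Fix $L$ large, and let $\kappa$ and then $\eta$ be small. There is a number $\delta_1=\delta/C$ such that the following hold.

a) If $V\in\D$ and $a$ is real with $\sup|a_e|\le\delta_1$, then $U(V,a)\in\D$. For complex $B,a$ with $\sup|B_e|<\delta$ and $\sup|a_e|<2\delta_1$, the field $U(e^BV,a)$ is carried to $e^{B'}U(V,0)$, with $\sup|B'_e|<\delta/2$, by a gauge transformation $e^\omega$ with $\omega$ linear in $B$.

b) $\T$ is a bounded operator on densities and preserves $\mathfrak m$. The density $\T q_k-q_{k+1}$ has no quadratic term and has norm at most $C\eta^2\delta^2$.

c) Let $\sigma=q_k+\tau$ with $\|\tau\|\le\eta\delta^2$, and let $\Phi(V,a)=\sum_x\sigma_x(U(V,a))$. Then $\nabla_a\Phi(e^BV,a)-h^Va$ has size $C\eta\delta$ at rate $4\kappa$, in the variables $(V,B,a)$.

d) Let $h_t=1-t+th^V$ for $0\le t\le1$. The kernel of $e^{-\theta h_t}$ is bounded by $Ce^{-c\theta-8\kappa|y-y'|}$.
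\end{lemma}

\begin{proof}
a) By Lemma \ref{lemlin} and linearization, the plaquettes of $U(V,a)$ are bounded by $C_0\delta L^{-2}+C\delta^2+C|a|$. This gives the first claim.

For the second it suffices, by linearization, to treat the linear theory with $a=0$. Let $A$ be the linear minimizer over $B$, in the tree gauge. Since $|dA|\le C_0\delta L^{-2}$, we have $|A|\le C_0\delta/L$ inside blocks. Hence $A$ varies by at most $C_0\delta$ over a face, and the constraint gives $|A|\le C_0\delta$ there. On the blocks adjacent to $\mathcal B(y)$, let $\omega_y(x)$ be the sum of $A$ along a staircase from $Ly$ to $x$. Then $|\omega_y|\le C_0\delta$ and $|A-d\omega_y|\le C_0\delta/L$. Let $\chi_y$ be the piecewise multilinear partition of unity at scale $L$, and put $\omega=\sum\chi_y\omega_y$. Then $|A-d\omega|\le C_0\delta/L$, which is less than $\delta/4$ for large $L$.

b) By a) and gauge invariance, $\sigma_x(U(e^BV,a))$ is holomorphic and bounded by $\|\sigma\|$. Suppose that two sets of data agree on a coarse cube of radius $r$. The fine fields then differ by at most $C\delta e^{-c_0r}$ on the cube of radius $Lr/2$. Truncate \eqref{balls} at that radius and apply Cauchy's estimate. We find that $\sigma_x(U(V,a))$ has size $C\|\sigma\|$ at rate $\min(L\kappa/2,c_0)$. Thus $\T$ is bounded. It preserves $\mathfrak m$ by the last assertion of Lemma \ref{lemlin}. The quadratic terms of $\T q_k$ and $q_{k+1}$ agree by construction, and the norm bound follows by linearization.

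c) For $q_k$ this is linearization, because in the linear theory the gradient vanishes at $a=0$. For $\tau$, differentiate the bound just proved and sum over $x$. This costs a factor $C/\delta$ in size and a factor $3$ in rate.

d) For $V=1$, the symbol of $h_t$ has real part bounded below in a complex strip whose width depends only on $L$. This gives the bound, with a spatial rate larger than $16\kappa$. Fix $\theta$ so large that the weighted norm of this kernel is at most $1/4$. For this $\theta$, linearization shows that the kernel for general $V$ differs from the transported flat kernel by $O(\delta^{1/2})$, in the norm with rate $8\kappa$. Now use the semigroup property.
\end{proof}

\subsection{One step}

On a torus, let $\U$ be the set of fields gauge equivalent to some $U(V,a)$ with $V\in\D$ and $\sup|a_e|\le\delta_1$. By Lemma \ref{lemfiber}, $\U\subset\D$. We abbreviate $\sum_{x\in\TT}\sigma_x$ to $\sum\sigma$.

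\begin{proposition}\label{propstep}
Let $\sigma=q_k+\tau$ with $\|\tau\|<\eta\delta^2$, and let $\beta\ge C_N$. There is a density $\sigma'$ with the following properties.

a) In norm,
\[
\sigma'=\sigma'_\infty(\tau)+\beta^{-1}\Gamma(\tau)+O(C_N\beta^{-3/2}).
\]
Here $\sigma'_\infty$ and $\Gamma$ are holomorphic in $\tau$, $\|\Gamma\|\le C_N$, and
\[
\|\sigma'_\infty-q_{k+1}-\T\tau\|\le C\eta^2\delta^2 .
\]

b) The quadratic term of $\sigma'_\infty-q_{k+1}-\T\tau$ depends only on the quadratic term of $\tau$, and vanishes to second order in it.

c) Let $\tau$ be real, and let $s$ be the smallest side of the coarse torus. The image under $Q$ of the measure $1_\U\,e^{-\beta\sum\sigma}dU$ is
\[
\mathrm{const}\cdot1_\D\,e^{-\beta\sum\sigma'+\mathrm{err}}\,dV,\qquad
|\mathrm{err}|\le C_N\big(\beta^2|\TT|^2e^{-c\beta}+|\TT|e^{-cs}\big).
\]
Moreover $\Phi(V,\cdot)$ is strictly convex on $\sup|a_e|\le\delta_1$, and its minimum is $\sum\sigma'_\infty(V)$.
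\end{proposition}

\begin{proof}
Put $\tilde\Phi=\Phi-\beta^{-1}\sum\log j_y$, and interpolate:
\[
\Phi_t(a)=(1-t)|a|^2/2+t\big(\tilde\Phi(V,a)-\tilde\Phi(V,0)\big).
\]
By Lemma \ref{lemfiber}, $\nabla\Phi_t=h_ta+\mathcal N_t(a)$, where $\mathcal N_t$ has size $C\eta\delta$ at rate $4\kappa$. So $\mathcal N_t$ has Lipschitz constant $C\eta$, both in $\ell^\infty$ and with exponential weights of rate $3\kappa$.

Let $Z_e(\theta)$, $\theta\in\mathbb R$, be independent stationary $\kf$ valued Ornstein-Uhlenbeck processes, with $dZ=-Z\,d\theta+\sqrt2\,dW$. Fix $\delta_2=\delta_1/C$ with $C$ large. Put $z_e=\beta^{-1/2}Z_e$ when this has norm less than $\delta_2$, and $z_e=0$ otherwise. Consider the equation
\begin{equation}\label{langevin}
a(\theta)=z(\theta)+\int_{-\infty}^\theta e^{-(\theta-\theta')h_t}\big[(1-h_t)z-\mathcal N_t(a)\big](\theta')\,d\theta'.
\end{equation}
By Lemma \ref{lemfiber} d) it is a contraction in $\ell^\infty$. Its solution satisfies
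\[
|a|\le C(\sup|z|+\eta\delta)\ll\delta_1 .
\]
The solution is holomorphic in $B$, $\tau$ and $\beta^{-1}$, and in $z$ for $\sup|z|<2\delta_2$. By uniqueness it does not depend on how the coarse field is written as $e^BV$.

Subtract the equations for two sets of data and use the weighted contraction. This shows that $a_y(0)$ has size $C\delta$ at rate $3\kappa$, where for $z$ we use cubes in $(\theta,y)$. At $z=0$ its size is $C\eta\delta$.

Write $a^t$ for the solution at $\theta=0$, and define
\[
\rho_y=\int_0^1\!\!\int_0^1\big\langle\nabla_{a_y}\tilde\Phi(V,ua^t)-ua^t_y,\ a^t_y\big\rangle\,du\,dt,
\]
\[
\sigma'_y=(\T\sigma)_y-\beta^{-1}\log j_y(V,\alpha^0)+\E\rho_y .
\]
We subtract the value at $V=1$ and average over the point group. The result is gauge invariant because the law of $z$ is $\operatorname{Ad}$ invariant at each site.

a) Define $\sigma'_\infty$ by setting $z=0$ and $\beta^{-1}=0$. Both factors in $\rho_y$ then have size $C\eta\delta$, which with Lemma \ref{lemfiber} b) gives the last bound.

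In general, write $\rho_y=\sum_r\rho_{y,r}$, where $\rho_{y,r}$ depends on $z$ only in the cube of radius $r$ in $(\theta,y)$. By \eqref{interp} the size of $\rho_{y,r}$ at rate $\kappa$ in $(V,B)$ is at most $Ce^{-cr}$. Expand each $\rho_{y,r}$ to second order in $z$ and to first order in $\beta^{-1}$. The terms odd in $z$ have mean zero. The maximum of $|z|$ over the cube has moments of order $C_Nr\beta^{-1/2}$. Finally
\begin{equation}\label{outail}
\mathbb P\Big(\sup_{0\le\theta\le1}|Z_e(\theta)|\ge\delta_2\beta^{1/2}\Big)\le C_Ne^{-c\beta},
\end{equation}
where $c$ does not depend on $N$. This proves the expansion.

b) At $z=0$ and $\beta^{-1}=0$, and to first order in $B$ at $V=1$, both factors in $\rho_y$ depend only on the quadratic term of $\tau$. They vanish with it.

c) On the torus, $\Phi_t$ is uniformly convex on the box $\sup|a_e|\le\delta_1$, by Lemma \ref{lemfiber} c), d). Let $\langle\cdot\rangle_t$ be the mean for the probability measure proportional to $e^{-\beta\Phi_t}$ on the box. Then
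\[
-\beta^{-1}\log\int e^{-\beta\tilde\Phi}da=\mathrm{const}+\tilde\Phi(V,0)+\int_0^1\big\langle\tilde\Phi(V,a)-\tilde\Phi(V,0)-\tfrac12|a|^2\big\rangle_t\,dt .
\]
This measure is invariant for the equation $da=-\nabla\Phi_t\,d\theta+\sqrt{2/\beta}\,dW$ with reflection at the boundary of the box.

Solve \eqref{langevin} with periodic noise. Outside an event of probability $C_N\beta|\TT|e^{-c\beta}$, no truncation occurs during $[-\beta,0]$. The solution of \eqref{langevin} then solves the reflected equation on this interval, since it stays inside the box. Compare it with the stationary solution driven by the same noise. By convexity their distance at time $0$ is at most $C|\TT|e^{-c\beta}$. So the last integral is $\sum_y\E\rho_y$, computed with periodic noise, up to the first error term divided by $\beta$.

Periodic and independent noise give the same law to $\rho_{y,r}$ when $2r+1<s$. By the expansion in a), the remaining terms change $\E\rho_y$ by at most $C_N\beta^{-1}e^{-cs}$. This gives the second error term. For $z=0$ and $\beta^{-1}=0$ the solution is the minimizer, and the same formula computes the minimum exactly.

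It remains to justify the average over the point group. A lattice symmetry changes the coordinates $a$ by a map with Lipschitz constant $C$, which moves the origin by $O(\delta^2)$. The coupling shows that all but a fraction $C_N\beta|\TT|e^{-c\beta}$ of the integral comes from $\sup|a_e|\le C(\delta_2+\eta\delta)$. This set lies in the boxes of all the symmetric charts. So all these charts give the same integral, within the stated error.
\end{proof}

\subsection{Iteration}

\begin{lemma}\label{lemirr}
One can fix $\kappa$ and $J$ so that, for small $\eta$, $\|\T^J\tau\|\le\frac14\|\tau\|$ whenever $\mathfrak m(\tau)=0$.
\end{lemma}

\begin{proof}
Let $\Lambda=L^J$. Let $U$ be obtained from $e^BV$ by $J$ applications of $V\mapsto U(V,0)$, and let $x$ lie in the $\Lambda$-block at $y$. In the linear theory the curvature of $U$ is an average of some $f_{L^k\Lambda}$. So by Lemma \ref{lemlin} and linearization, on the cube of radius $r\le\Lambda$ about $x$ the field $U$ is $e^A$ in the axial gauge, with
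\[
A=A_0+O(\delta\Lambda^{-5/2}r^{3/2})+O(C_J\delta^2).
\]
Here $dA_0$ is constant and $A_0=O(\delta\Lambda^{-2}r)$. The identity $\tau_{x,r}(U)=\tau_{x,r}(e^A)$ holds for small real $B$, and hence for complex $B$.

Expand each $\tau_{x,r}$ to second order in $A$. The sum over all $r$ of the quadratic terms at $A_0$ vanishes, because $\mathfrak m(\tau)=0$. The terms with $r>\Lambda$ are $O(e^{-c\Lambda})\|\tau\|$. Hence $|\tau_x(U)|\le C(\Lambda^{-9/2}+C_J\delta)\|\tau\|$. Summing over the $\Lambda^4$ sites gives $|\T^J\tau|\le C\Lambda^{-1/2}\|\tau\|$ when $\delta$ is small.

On the other hand, suppose that $\Lambda\kappa\ge2c_0$. The proof of Lemma \ref{lemfiber} b), applied to the composite map, shows that $\T^J\tau$ has size $C\,C_1^J\|\tau\|$ at a rate $c_0$, where $C_1$ depends only on $L$. Choose $m\ge2$ with $C_1^{1/m}\le L^{1/8}$, and fix $\kappa\le c_0/m$. Then \eqref{interp} gives $\|\T^J\tau\|\le C\Lambda^{-1/8}\|\tau\|$. Take $J$ large.
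\end{proof}

Let $\sigma_0$ be Wilson's density, with each plaquette shared equally by its four corners, and let $\beta_0=\beta$. Given $(\sigma_k,\beta_k)$, apply Proposition \ref{propstep} and put
\[
\sigma_{k+1}=\sigma'/\mathfrak m(\sigma'),\qquad\beta_{k+1}=\mathfrak m(\sigma')\beta_k,\qquad\tau_k=\sigma_k-q_k .
\]
Thus $\mathfrak m(\tau_k)=0$. Define $\sigma^\infty_k=q_k+\tau^\infty_k$ in the same way, using $\sigma'_\infty$ in place of $\sigma'$. None of these objects depends on the torus.

\begin{proposition}\label{propflow}
One can fix $\eta$, independently of $N$, so that the following holds for all $\beta_*\ge C_N$. As long as $\beta_0,\dots,\beta_k\ge\beta_*$,
\begin{gather}
\|\tau_k\|<\eta\delta^2,\qquad\|\tau_k-\tau_k^\infty\|\le C_N/\beta_k,\label{tauk}\\
\beta_{k+1}=\beta_k+\gamma_k+O(C_N\beta_k^{-1/2}),\label{betak}
\end{gather}
where the $\gamma_k$ are bounded numbers that do not depend on $\beta$.
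\end{proposition}

\begin{proof}
On densities with $\mathfrak m(\tau)=0$ and $\|\tau\|<\eta\delta^2$, let
\[
R_k(\tau)=\sigma'_\infty/\mathfrak m(\sigma'_\infty)-q_{k+1}.
\]
This map is holomorphic and equals $\T\tau+O(C\eta^2\delta^2)$. So on a ball of radius $\eta\delta^2/C_J$, a composite of $J$ such maps equals $\T^J\tau+O(C_J\eta^2\delta^2)$. By Lemma \ref{lemirr} and Cauchy's estimate, for small $\eta$ this composite has Lipschitz constant $1/2$ on half of that ball. It maps the half ball into a concentric ball of half its radius. Also $\|\tau_0\|\le C\eta^2\delta^2$, by linearization.

Since $\tau_{k+1}=R_k(\tau_k)+O(C_N/\beta_k)$, we obtain $\|\tau_k\|<\eta\delta^2$ and
\[
\|\tau_k-\tau_k^\infty\|\le C_N\sum_{i<k}2^{-(k-i)/J}\beta_i^{-1}.
\]
This gives \eqref{tauk}, provided that the earlier increments of $\beta_i$ are bounded and $\beta_*$ is large.

By Proposition \ref{propstep} b), $\tau_k^\infty$ has no quadratic term. The same statement and Cauchy's estimate then give
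\[
\mathfrak m(\sigma'_\infty(\tau_k))=1+O(C_N\|\tau_k-\tau_k^\infty\|^2).
\]
So Proposition \ref{propstep} a) yields \eqref{betak}, with $\gamma_k=\mathfrak m(\Gamma(\tau_k^\infty))$. For large $\beta_*$ the increment is at most $\sup|\gamma_i|+1$, which closes the induction.
\end{proof}

\section{Asymptotic freedom}\label{secAF}

We are going to identify the numbers $\gamma_k$ by computing one finite dimensional integral in two ways. In this section all constants may depend on $N$, but not on $k$.

\begin{theorem}\label{thmAF}
$\displaystyle\sum_{i<k}\gamma_i=-b\,k\log L+O(1)$.
\end{theorem}

Let $\Lambda=L^k$ and $T=i\operatorname{diag}(1,-1,0,\dots,0)$. On the continuum torus with sides $(M_1,M_1,10,10)$ take two diagonal connections. The first is flat, and the second has constant curvature $2\pi M_1^{-2}\,T\,dx^1\wedge dx^2$. Give both the same regular holonomy around the fourth direction. Let $U^0$ and $U^1$ be their holonomies on the lattice of spacing $1/\Lambda$.

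Both fields are critical points of $S$, and the stabilizer of each is the maximal torus. The nontrivial plaquettes of $U^1$ equal $e^{\varphi T}$, where $\varphi=2\pi(M_1\Lambda)^{-2}$. So $S(U^1)=S_\infty(1+O(\varphi^2))$, where $S_\infty>0$ does not depend on $k$.

Let $D$ be the covariant differential on 0-forms. Let $H$ be the Hessian of $S$ plus $DD^*$. These operators split into a block for the diagonal matrices and one block for each positive root $\alpha$. A root space is a complex line, of charge $e$ given by $\alpha(T)=ie$. Let $\Delta_\varphi=D^*D$ be the scalar magnetic Laplacian on it. Expanding \eqref{wilson} shows that on this block
\begin{equation}\label{weitz}
H=\Delta_\varphi\otimes1_4+\varphi W .
\end{equation}
Here $W$ is a bounded covariant operator of finite range. At $\varphi=0$ its symbol $W(\xi)$ is smooth. On constant forms \eqref{weitz} reduces to the continuum formula $Ha_\mu=D^*Da_\mu-2[F_{\mu\nu},a_\nu]$, so $W(0)$ has eigenvalues $2e,-2e,0,0$.

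The regular holonomy gives $\Delta_\varphi\ge c\Lambda^{-2}$, uniformly in $M_1$. Fix $M_1$ so large that also $H\ge c\Lambda^{-2}$ on the root blocks, and that the level $k$ fields lie well inside $\D$.

\begin{lemma}\label{lemdet}
Let $\mathcal L$ be the sum over the positive roots of $2\log\det\Delta_\varphi-\log\det H$, with complex determinants. Then
\[
\mathcal L(U^1)-\mathcal L(U^0)=b\,S_\infty\log\Lambda+O(1).
\]
\end{lemma}

\begin{proof}
The left side is the sum over roots of the integral against $dt/t$ of the change in $\operatorname{Tr}e^{-tH}-2\operatorname{Tr}e^{-t\Delta_\varphi}$. The range $t\ge\Lambda^2$ contributes $O(1)$, by the spectral gap and the diamagnetic inequality. For $t\le\Lambda^2$, paths that wind around the torus contribute $O(1)$. So we may use the trace per site on $\Z^4$, which is even in $\varphi$. Since $\varphi^2|\TT|=O(1)$, the range $t\le1$ also contributes $O(1)$.

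Let $1\le t\le\Lambda^2$. The flat heat kernel on the diagonal is $p_t=(4\pi t)^{-2}(1+O(1/t))$. The magnetic kernel between nearby points, closed up by a parallel transport, is the flat one times $\E e^{ie\varphi\mathcal A}$. Here $\mathcal A$ is the signed area of a random walk bridge in the $12$ plane. Reversing and reflecting the bridge shows that $\E\mathcal A=O(1)$. Also $\E\mathcal A^{2m}=O(t^{2m})$.

For a loop, the increments of each coordinate are exchangeable with sum zero. Their rate is $v=2+O(1/t)$, so each coordinate has covariance $v(\min(s,s')-ss'/t)$. This gives $\E\mathcal A^2=v^2t^2/12$. Hence the diagonal of $e^{-t\Delta_\varphi}$ is
\[
p_t\big(1-e^2\varphi^2t^2/6\big)+O(\varphi^2t^{-1}+\varphi^3t).
\]

Now apply Duhamel's formula to \eqref{weitz}. The term of first order in $\varphi W$ is linear in $\varphi$, up to $O(\varphi^2t^{-1}+\varphi^3t)$, and the linear part must vanish by evenness. The second order term is
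\[
\tfrac12\varphi^2t^2\int\tr W(\xi)^2\,e^{-t\Delta_0(\xi)}\frac{d\xi}{(2\pi)^4}+O(\varphi^3t)
=4e^2\varphi^2t^2p_t+O(\varphi^2t^{-1/2}+\varphi^3t).
\]
The remainder is $O(\varphi^3t)$. So the change per site is
\[
\Big(4-\frac46+\frac26\Big)\frac{e^2\varphi^2}{16\pi^2}+O(\varphi^2t^{-1/2}+\varphi^3t).
\]
The errors contribute $O(1)$. Now $\sum_{\alpha>0}e^2=N|T|^2/2$ and $|\TT|\varphi^2|T|^2/2=S_\infty$. The main term is therefore $\frac{11}{3}\frac{N}{16\pi^2}S_\infty\log\Lambda^2$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmAF}]
Let $\iota=0$ or $1$. The $X_\Gamma$ in the definition of $Q$ have mean zero for these fields. So $Q^iU^\iota$ consists of the holonomies of the same continuum connection on a coarser lattice. In particular $V^\iota=Q^kU^\iota$ does not depend on $k$. Each $Q^iU^\iota$ has fiber coordinates $a=O(\delta^2)$. By induction and convexity, it is a critical point of $\sum\sigma^\infty_i$ and is the minimizer on its fiber. Hence $\sum\sigma_k^\infty(V^\iota)=S(U^\iota)$.

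Near the gauge orbit of $V^\iota$, choose a smooth gauge invariant function $P$ which vanishes to second order on the orbit. Choose it so that its Hessian at $V^\iota$ is the orthogonal projection onto constant diagonal 1-forms. Let $I^\iota$ be the integral of $e^{-\beta S(U)-\beta P(Q^kU)}$ over those $U$ with $Q^iU\in\U$ for $i<k$ and with $Q^kU$ in a small neighborhood of this orbit. We keep $k$ fixed and let $\beta\to\infty$.

Transversally to the gauge orbit, the Hessian of $S+P\circ Q^k$ at $U^\iota$ is at least $c\Lambda^{-2}$. On the root blocks this is the gap above. On the diagonal block it is the Poincar\'e inequality, with $P$ controlling the constants.

Apply Laplace's method. The volume of the orbit is a constant times $\det'(D^*D)^{1/2}$. The transversal determinant is the determinant of the Hessian plus $DD^*$, divided by $\det'(D^*D)$. On the diagonal blocks the two backgrounds differ only by factors $\cos\varphi=1+O(\varphi^2)$ in the Hessian of $S$, and these change the logarithm of the determinant by $O(1)$. So Lemma \ref{lemdet} gives
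\begin{equation}\label{lap1}
\log(I^1/I^0)=-\beta S(U^1)+bS_\infty\log\Lambda+O(1).
\end{equation}

Next compute $I^\iota$ by applying Proposition \ref{propstep} c) $k$ times. As $\beta\to\infty$ the errors add up to $O(1)$, because the sides of the intermediate tori grow geometrically. By Proposition \ref{propflow}, what remains is the integral of
\[
\exp\Big(-\beta\big(\textstyle\sum\sigma_k^\infty+P\big)-\big(\sum_{i<k}\gamma_i\big)\sum\sigma_k^\infty+O(1)\Big)
\]
on a lattice that does not depend on $k$. The transversal Hessian of $\sum\sigma^\infty_k+P$ at $V^\iota$ is bounded above, by Cauchy's estimate.

It is also bounded below. Modulo infinitesimal gauge transformations, the derivative of $Q$ at $Q^iU^\iota$ is the linear average with unitary transports inserted, plus $O(L^{2i}\varphi)$. Its norm is thus at most $L^{-1}+CL^{2i}\varphi$. So the derivative of $Q^k$ has norm at most $C\Lambda^{-1}$, modulo gauge. The coarse Hessian is the minimum of the fine one over a fiber of this derivative, and is therefore at least $c$.

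Laplace's method now gives
\[
\log(I^1/I^0)=-\Big(\beta+\sum_{i<k}\gamma_i\Big)S(U^1)+O(1).
\]
Compare this with \eqref{lap1}.
\end{proof}

\section{Large fields}\label{secLF}

\begin{notation}
On a torus let $\nu_k$ be the probability measure proportional to $1_\D\,e^{-\beta_k\sum\sigma_k}dU$. The \emph{energy} of $U\in\D$ in a region is the sum of $|F_p|^2$ over the plaquettes of that region. Given an integer $R_1$, let $\G(e)$ be the set of $U\in\D$ whose energy in every cube of radius $R_1$ is at most $e$.

Put $e_1=\delta^2/4$. The plaquettes of $QU$ and the coordinates of $U$ are bounded by $C$ times the nearby plaquettes of $U$. So there is a number $e_0>0$, independent of $N$ and of $R_1$, such that
\begin{equation}\label{incl}
\G(e_0)\subset\U,\qquad Q\,\G(e_0)\subset\G(e_1).
\end{equation}
\end{notation}

The next theorem recovers the loss from $e_0$ to $e_1$. It is essential that the rate $c$ does not depend on $N$.

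\begin{theorem}\label{thmLF}
There is a choice of $R_1=R_1(N)$ such that, on every torus of side at least $C_N$, and for $k$ as in Proposition \ref{propflow},
\[
\nu_k\big(\G(e_1)\setminus\G(e_0)\big)\le C_N|\TT|\,\beta_k^{C_N}e^{-c\beta_k}.
\]
\end{theorem}

The proof depends on the following three lemmas. The first uses two theorems of Uhlenbeck \cite{Uh} in dimension three. If $r\int|F|^2\le\epsilon_N$ on a ball of radius $r$, then in some gauge $r\int|A|^4\le C_N$ on that ball. And a sequence of connections on a closed manifold, with curvature bounded in $L^2$, has a subsequence that converges weakly in $W^{1,2}$ after gauge transformations.

\begin{lemma}\label{lemS3}
A smooth $SU(N)$ connection on the unit sphere $S^3$ with $\int|F|^2\le E$ has a global $W^{1,4}$ gauge in which
\[
\int|A|^4\le C_N(1+E)^{7/6}.
\]
The gauge can be chosen so that $\int|A|^4\to0$ as $E\to0$.
\end{lemma}

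\begin{proof}
The last assertion follows from Uhlenbeck's compactness theorem, since flat connections on $S^3$ are trivial and $W^{1,2}$ is compact in $L^4$. In the rest of the proof constants may depend on $N$. Write $\ell=\log(2+E)$.

Let $r(x)$ be the largest $r\le1$ with $r\int_{B(x,r)}|F|^2\le\epsilon_N$. This function is 1-Lipschitz and is at least $c/(1+E)$. Moreover $r^{-4}\le C(1+\mathcal M|F|^2)$, where $\mathcal M$ is the maximal function. The weak type inequality and the lower bound on $r$ give $\int r^{-4}\le C(1+E)\ell$.

Choose a Whitney cover by balls $B_i=B(x_i,r(x_i)/4)$ of bounded overlap, with a partition of unity $\chi_i$ such that $|\nabla\chi_i|\le C/r(x_i)$. There are at most $C(1+E)^3$ balls. Let $u_i$ be Uhlenbeck's frame on $B_i$, and let $D$ be the covariant derivative. The function $w=\sum_i(|\nabla\chi_i|+\chi_i|Du_i|)$ satisfies
\[
\int w^4\le C(1+E)\ell .
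\]

Let $G_i$ be independent standard complex Gaussian $N\times(N-1)$ matrices, and put $s=\sum\chi_iu_iG_i$. Let $\lambda(x)$ be the smallest singular value of $s(x)$. At each point $s(x)$ is a Gaussian matrix with variance bounded above and below. The matrices of deficient rank have real codimension four, and $\mathbb P(\lambda(x)<t)\le Ct^4$.

With probability at least $3/4$ all $|G_i|\le C\ell$, and then $|\nabla\lambda|\le|Ds|\le C\ell w$. Divide $S^3$ into $O(t^{-3})$ regular cells of diameter $t$. On this event, Morrey's inequality bounds the oscillation of $\lambda$ on each cell by a deterministic number $o$, with $\sum o^4\le Ct\ell^4\int w^4$. So the probability that this event occurs and $\min\lambda<t$ is at most
\[
C\sum(o+t)^4\le Ct\Big(1+\ell^4\int w^4\Big).
\]
This is less than $1/4$ for $t=c(2+E)^{-2}$. For this $t$ we also have
\[
\E\int w^4\lambda^{-4}1_{\lambda\ge t}\le C\ell\int w^4 .
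\]
Hence there is a realization with $|Ds|\le C\ell w$, $\min\lambda\ge t$ and $\int w^4\lambda^{-4}\le C(1+E)\ell^2$.

The columns of $s(s^*s)^{-1/2}$ are orthonormal and have a unique completion to an $SU(N)$ frame $u$. This construction is equivariant, and $|Du|\le C|Ds|/\lambda$. Thus $\int|Du|^4\le C(1+E)\ell^6$.
\end{proof}

\begin{lemma}[Filling]\label{lemfill}
There is a nondecreasing function $\omega$, depending on $N$, with $\omega(0+)=0$ and $\omega(E)\le C_N(1+E)^{7/8}$, which has the following property. Let $U\in\D$ have energy at most $E/R$ on the boundary of a cube of radius $R$, where $R\ge R_0(E,N)$. Then $U$ can be changed inside the cube so that its energy in the cube is at most $\omega(E)$, and all its plaquettes there are less than $\delta/2$.
\end{lemma}

\begin{proof}
Constants may again depend on $N$. The plaquettes on the boundary are at most $(E/R)^{1/2}$, which is as small as we like. So on the boundary $U$ is the holonomy of a piecewise smooth connection, whose curvature on each cell is bounded by $C$ times the largest plaquette of that cell. This is the standard interpolation of \cite{Lu}. One extends the connection over the cells in order of dimension, in a gauge in which its boundary values are bounded by these plaquettes.

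Transfer this connection to $S^3$ by a dilation and a bi-Lipschitz map. Mollify it, approximating $A$ in $L^4$ and $F$ in $L^2$, and apply Lemma \ref{lemS3}. Morrey's inequality on each unit cell shows that, in the resulting gauge, the boundary edge variables are $e^{A_e}$ with
\[
R\sum|A_e|^4+R\sum|dA|^2\le X .
\]
Here $X\le C(1+E)^{7/6}$, and $X\to0$ as $E\to0$. By H\"older's inequality, $\sum|A_e|^2\le CRX^{1/2}$.

Let $\tilde A$ be the piecewise multilinear 1-form on the boundary whose edge integrals are the $A_e$. Both $\tilde A$ and $d\tilde A$ are bounded by the nearby lattice values. Pull $\tilde A$ back by the radial projection. Multiply it by a cutoff which falls from $1$ on the boundary to $0$ at depth $\theta R$, where $\theta=\min(1/2,X^{-1/4})$. Define the new edge variables as the exponentials of the edge integrals of this form.

The new field has the given boundary values, and its energy is at most
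\[
C\theta R\sum\big(|dA|^2+|A|^4\big)+C(\theta R)^{-1}\sum|A|^2\le C\big(\theta X+\theta^{-1}X^{1/2}\big)\le C\big(X^{3/4}+X^{1/2}\big).
\]
Its plaquettes tend to zero uniformly as $R\to\infty$. Finally, undo the gauge transformation on the boundary sites.
\end{proof}

\begin{lemma}\label{lemcomp}
Let $\sigma=\sigma_k$. On a torus, $\sum\sigma(U)$ lies between $c$ and $C$ times the total energy of $U\in\D$. If $U,U'\in\D$ differ only inside a cube $\mathcal C$, where they have energies $E$ and $E'$, then
\[
\sum\sigma(U)-\sum\sigma(U')\ge cE-CE'-C\mathcal W,\qquad
\mathcal W=\sum_pe^{-c\operatorname{dist}(p,\p\mathcal C)}|F_p|^2 .
\]
\end{lemma}

\begin{proof}
Let $w_x=\sum_pe^{-\kappa|p-x|/2}|F_p|^2$. By \eqref{quadr}, $|\sigma_x|\le Cw_x$ and $|\tau_{k,x}|\le C\eta w_x$.

In the linear theory the curvature at $p$ is an average of $f_{L^k}$ over the adjacent blocks. So Jensen's inequality and the Campbell-Hausdorff formula give
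\[
|F_p|^2\le C\sum_{|x-p|\le2}\big(q_{k,x}+\delta w_x\big).
\]
The constants here do not depend on $\eta$, which we may assume was chosen small. Since $q_k\ge0$, the first assertion follows. Summing over $x\in\mathcal C$ only, we get
\[
\sum_{x\in\mathcal C}\sigma_x(U)\ge cE-C\mathcal W,\qquad\sum_{x\in\mathcal C}\sigma_x(U')\le CE'+C\mathcal W .
\]
If $x$ is at distance $r$ from $\mathcal C$, only the terms of \eqref{balls} with radius at least $r$ differ. By \eqref{quadr},
\[
|\sigma_x(U)-\sigma_x(U')|\le Ce^{-\kappa r/4}\big(w_x(U)+w_x(U')\big).
\]
The sum of these terms is at most $C(E'+\mathcal W)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmLF}]
Let $U\in\G(e_1)$ have energy greater than $e_0$ in the cube of radius $R_1$ about $0$. Let $E_i$ be its energy in the cube of radius $2^iR_1$. Then
\begin{equation}\label{growth}
e_0\le E_i\le C\,16^i .
\end{equation}
By averaging, there is a radius $R\in(2^iR_1,2^{i+1}R_1]$ for which $R$ times the energy on the boundary is at most $C(E_{i+1}-E_i)$, and also $\mathcal W\le C16^i/R_1$. If $R_1$ is large in terms of $i$ and $N$, then Lemmas \ref{lemfill} and \ref{lemcomp} give a field $U'$ with
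\begin{equation}\label{gain}
\sum\sigma_k(U)-\sum\sigma_k(U')\ge cE_i-C\omega\big(C(E_{i+1}-E_i)\big)-C16^i/R_1 .
\end{equation}

We claim that for some $i\le I$ the second term on the right is less than half of the first, where $I$ depends on $N$ but not on $R_1$ or $U$. Suppose not. Since $\omega(0+)=0$ and $E_i\ge e_0$, the increments $E_{i+1}-E_i$ are then at least $c_N$. So $E_i$ grows at least linearly. Since $\omega(E)\le C_N(1+E)^{7/8}$, we also have $E_{i+1}\ge c_NE_i^{8/7}-1$. Once $E_i$ is large this forces doubly exponential growth, which contradicts \eqref{growth} after a bounded number of steps.

Now fix $R_1$ so large that \eqref{gain} applies for all $i\le I$, with its last term less than $ce_0/4$. Then $U'$ agrees with $U$ outside the cube of radius $2^{I+1}R_1$, its plaquettes are at most $\delta/2$, and its action is lower by $ce_0/4$.

Condition $\nu_k$ on the edges outside this cube. Consider the fields whose edges in the cube are within $1/\beta_k$ of those of $U'$. They lie in $\D$, they have Haar measure at least $c_N\beta_k^{-C_N}$, and on them $\beta_k\sum\sigma_k$ varies by at most $C_N$. So the conditional probability of the set of all such $U$ is at most $C_N\beta_k^{C_N}e^{-ce_0\beta_k/4}$. Sum over the centers of the cubes.
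\end{proof}

\section{The continuum limit}

Fix $\beta_*$ as in Proposition \ref{propflow}, and so large that the error in \eqref{betak} is at most $\frac b2\log L$ and $|\beta_{k+1}-\beta_k|\le\beta_*$. Let $n=n(\beta)$ be the first $k$ with $\beta_k\le2\beta_*$. By Theorem \ref{thmAF} and \eqref{betak}, $n$ is finite and $\beta_{n-j}\ge\beta_*+\frac b2j\log L-C_N$. Inserting this into the error term of \eqref{betak}, we obtain
\begin{equation}\label{betaj}
\beta_{n-j}=b\,j\log L+O\big(C_N(1+\sqrt j)\big),\qquad0\le j\le n .
\end{equation}
For $j=n$ this is \eqref{bare}. So far $N\ge2$ has been arbitrary.

\begin{theorem}\label{thmTV}
Let $N\ge N_0$ and let $M$ be even. There are $j_0$ and $C_{N,M}$ such that, for $j_0\le j\le n(\beta)$, the total variation distance between the law of $V^{(j)}$ and $\nu_{n-j}$ is at most $C_{N,M}L^{-3j}$.
\end{theorem}

The first step is supplied by the chessboard estimate \cite{FILS}, which applies because $\mu_\beta$ is reflection positive \cite{OS}. It says the following. Tile the torus by $\mathcal K$ closed cubes, an even number in each direction, and let $\mathcal E$ be an event that depends on one cube. Then $\mu_\beta(\mathcal E)^{\mathcal K}$ is at most the probability that the reflected copies of $\mathcal E$ occur in all the cubes.

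\begin{lemma}\label{lem0}
If $N$ is large, then $\mu_\beta(\G(e_1)^c)\le C_{N,M}L^{-3n}$.
\end{lemma}

\begin{proof}
Suppose that the condition defining $\G(e_1)$ fails in some cube of radius $R_1$. We claim that the plaquettes in the concentric cube of radius $R_1+1$ have total action at least
\[
s_0=\min\big(c\delta^2,\ 18\pi^2/N\big).
\]
If their action is less than $c\delta^2$, they have logarithms $X_p\in\mathfrak u(N)$ with $\sum|X_p|^2<e_1$. So some $X_p$ in the smaller cube has trace $2\pi im_p\ne0$. By the Bianchi identity, the signed sum of the integers $m_p$ over the faces of a 3-cube vanishes. Each of the four 3-cubes that contain $p$ therefore has another face with $m\ne0$. This gives five such plaquettes. Each has action at least $0.9\cdot4\pi^2/N$, because its eigenvalue angles are small and add up to a nonzero multiple of $2\pi$. This proves the claim.

Tile the torus by cubes of side $L^m\ge4R_1+8$, with the given cube at the center of one of them. The partition function is at least $(c_N\beta^{-d/2})^{4|\TT|}$. So the chessboard estimate bounds the probability of failure in the given cube by $C_N\beta^{C_N}e^{-\beta s_0}$.

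For large $N$ we have $s_0=18\pi^2/N$, and \eqref{bare} gives $\beta s_0=(8.25+o(1))\,n\log L$. There are $M^4L^{4n}$ cubes to consider.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmTV}]
Let $\pi_k$ be the law of $Q^kU$, and let
\[
d_k=\|\pi_k-\nu_k\|_{TV}+\pi_k(\G(e_1)^c).
\]
Since $\nu_0$ is $\mu_\beta$ conditioned on $\D$, Lemma \ref{lem0} gives $d_0\le C_{N,M}L^{-3n}$.

Let $\epsilon_k$ be the sum of the error bounds in Proposition \ref{propstep} c) and Theorem \ref{thmLF}. The torus at level $k=n-j$ has side $ML^j$. By \eqref{betaj},
\[
\epsilon_{n-j}\le C_{N,M}\,j^{C_N}L^{8j}L^{-cbj}e^{C_N\sqrt j}+C_{N,M}L^{4j}e^{-cL^{j-1}} .
\]
Here $c$ does not depend on $N$, while $b=11N/24\pi^2$. Choose $N_0$ so that $cb\ge12$ and Lemma \ref{lem0} applies. Then $\epsilon_{n-j}\le C_{N,M}L^{-3j}$.

For $j\ge j_0$, Theorem \ref{thmLF} gives $\nu_k(\G(e_0)^c)\le d_k+\epsilon_k$. Hence $\pi_k(\G(e_0)^c)\le2d_k+\epsilon_k$. By \eqref{incl},
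\[
\pi_{k+1}(\G(e_1)^c)\le2d_k+\epsilon_k .
\]
By \eqref{incl} and Proposition \ref{propstep} c), the image of $\nu_k$ under $Q$ is within $d_k+C\epsilon_k$ of $\nu_{k+1}$. Therefore
\[
d_{k+1}\le4d_k+C\epsilon_k .
\]
Since $L^3>4$, it follows that $d_{n-j}\le C_{N,M}L^{-3j}$.
\end{proof}

\begin{lemma}\label{lemen}
Let $\mathcal E$ be the total energy, on a torus of side $s\ge\beta_k^2$. There is a constant $A=A(N)$ such that
\[
\nu_k\Big(A^{-1}\le\frac{\beta_k\mathcal E}{|\TT|}\le A\Big)\ge1-2e^{-|\TT|}.
\]
\end{lemma}

\begin{proof}
Write $\beta=\beta_k$. The set $\mathcal X$ of fields with all $|\log U_e|\le\beta^{-1/2}$ has Haar measure at least $(c_N\beta^{-d/2})^{4|\TT|}$. A gauge transformation that takes one point of $\mathcal X$ to another has neighboring values within $C\beta^{-1/2}$ of each other. Such transformations have measure at most $(C_N\beta^{-d/2})^{|\TT|-1}$. So the gauge saturation of $\mathcal X$ has measure at least $(c_N\beta^{-3d/2})^{|\TT|}$. By Lemma \ref{lemcomp}, the normalizing constant of $\nu_k$ satisfies a bound of the same form.

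For an upper bound, keep only the plaquettes that contain the first direction. Integrate the edges in the other three directions in order of decreasing first coordinate. This gives, for $t\ge1$,
\[
\int_\D e^{-t\mathcal E}dU\le C_N^{|\TT|}\,t^{-(3d/2)(|\TT|-s^3)} .
\]
Note that $\beta^{s^3}\le e^{|\TT|}$. Taking $t=c\beta$ and using Lemma \ref{lemcomp}, we find that $\beta\mathcal E>A|\TT|$ has probability at most $(C_Ne^{-cA})^{|\TT|}$. Taking $t=A\beta$, we find that $\beta\mathcal E<|\TT|/A$ has probability at most $(C_NA^{-d})^{|\TT|}$. Choose $A$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $i\ge j_0$. The measures $\nu_{n-i}$ live on a fixed finite lattice. By \eqref{betaj}, \eqref{tauk} and Cauchy's estimate, their densities on $\D$ are uniformly bounded and equicontinuous as $\beta\to\infty$. Choose a subsequence along which they converge in total variation for every $i$.

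By Theorem \ref{thmTV}, for $i\ge\max(j,j_0)$ the law of $V^{(j)}$ is within $C_{N,M}L^{-3i}$ of the image of $\nu_{n-i}$ under $Q^{i-j}$. Since $i$ is arbitrary, the laws of $V^{(j)}$ converge in total variation. The limits are consistent under $Q$, and so define the law of the whole sequence.

The invariances in a) hold for every $\beta$. Since $L$ is odd, a plane midway between sites of the unit lattice is also midway between sites at every level, and is a union of block faces. The edges of $V^{(j)}$ on one side of it depend only on the edges of $U$ on that side. So reflection positivity follows from the reflection positivity of $\mu_\beta$ in planes between sites \cite{OS}. All these properties pass to the limit.

For b), let $j$ be so large that $ML^j\ge\beta_{n-j}^2$. On $\D$ the Wilson action is comparable to the energy. So \eqref{betaj}, Theorem \ref{thmTV} and Lemma \ref{lemen} show that the inequalities in \eqref{running} fail at level $j$ with probability at most $C_{N,M}L^{-3j}$, uniformly in $\beta$. The same bound holds in the limit, and the Borel-Cantelli lemma completes the proof.
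\end{proof}

\begin{remark}
The size of $N$ was used only to make the errors in this section summable. Sections \ref{secEA}, \ref{secAF} and \ref{secLF} hold for every $N\ge2$. For $SU(2)$ or $SU(3)$ the same argument controls the theory on lattices of side up to $e^{c\beta}$. But our constant $c$ is too small to reach the scale at which the coupling becomes strong, and large fields would then have to be handled where they occur.
\end{remark}

\begin{thebibliography}{BCHZ}
\bibitem[B1]{B1} T. Balaban, \emph{Propagators and renormalization transformations for lattice gauge theories I}, Comm. Math. Phys. 95 (1984), 17--40.
\bibitem[B2]{B2} T. Balaban, \emph{Averaging operations for lattice gauge theories}, Comm. Math. Phys. 98 (1985), 17--51.
\bibitem[B3]{B3} T. Balaban, \emph{Renormalization group approach to lattice gauge field theories I}, Comm. Math. Phys. 109 (1987), 249--301.
\bibitem[B4]{B4} T. Balaban, \emph{Large field renormalization II}, Comm. Math. Phys. 122 (1989), 355--392.
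\bibitem[BCHZ]{BCHZ} B. Bringmann, S. Cao, M. Hairer and W. Zhao, \emph{Construction of the 2D non-Abelian Yang-Mills-Higgs measure via stochastic quantisation}, arXiv:2611.03640.
\bibitem[CC]{CC} S. Cao and S. Chatterjee, \emph{The Yang-Mills heat flow with random distributional initial data}, arXiv:2111.10652.
\bibitem[CCHS]{CCHS} A. Chandra, I. Chevyrev, M. Hairer and H. Shen, \emph{Stochastic quantisation of Yang-Mills-Higgs in 3D}, arXiv:2201.03487.
\bibitem[CG1]{CG1} N. Charalambous and L. Gross, \emph{The Yang-Mills heat semigroup on three-manifolds with boundary}, Comm. Math. Phys. 317 (2013), 727--785.
\bibitem[CG2]{CG2} N. Charalambous and L. Gross, \emph{Neumann domination for the Yang-Mills heat equation}, arXiv:1405.6496.
\bibitem[CM]{CM} I. Chevyrev and H. Mirsajjadi, \emph{Local well-posedness of subcritical non-linear heat equations with Gaussian initial data}, arXiv:2410.11638.
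\bibitem[FS]{FS} M. Faizal and A. Shabir, \emph{Reflection-positive construction of a four-dimensional $SU(N)$ Yang-Mills theory with mass gap and confinement}, arXiv:2606.19362.
\bibitem[FILS]{FILS} J. Fr\"ohlich, R. Israel, E. Lieb and B. Simon, \emph{Phase transitions and reflection positivity I}, Comm. Math. Phys. 62 (1978), 1--34.
\bibitem[FuS]{FuS} T. Funaki and H. Spohn, \emph{Motion by mean curvature from the Ginzburg-Landau $\nabla\phi$ interface model}, Comm. Math. Phys. 185 (1997), 1--36.
\bibitem[GK]{GK} K. Gaw\c{e}dzki and A. Kupiainen, \emph{A rigorous block spin approach to massless lattice theories}, Comm. Math. Phys. 77 (1980), 31--64.
\bibitem[GW]{GW} D. Gross and F. Wilczek, \emph{Ultraviolet behavior of non-Abelian gauge theories}, Phys. Rev. Lett. 30 (1973), 1343--1346.
\bibitem[Gr]{Gr} L. Gross, \emph{The Yang-Mills heat equation with finite action}, arXiv:1606.04151.
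\bibitem[HKL]{HKL} R. Hardt, D. Kinderlehrer and F.-H. Lin, \emph{Stable defects of minimizers of constrained variational principles}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 5 (1988), 297--322.
\bibitem[JW]{JW} A. Jaffe and E. Witten, \emph{Quantum Yang-Mills theory}, in The Millennium Prize Problems, Clay Math. Inst., 2006, 129--152.
\bibitem[Lu]{Lu} M. L\"uscher, \emph{Topology of lattice gauge fields}, Comm. Math. Phys. 85 (1982), 39--48.
\bibitem[MRS]{MRS} J. Magnen, V. Rivasseau and R. S\'en\'eor, \emph{Construction of $YM_4$ with an infrared cutoff}, Comm. Math. Phys. 155 (1993), 325--383.
\bibitem[Ni]{Ni} N. K. Nielsen, \emph{Asymptotic freedom as a spin effect}, Amer. J. Phys. 49 (1981), 1171--1178.
\bibitem[OS]{OS} K. Osterwalder and E. Seiler, \emph{Gauge field theories on a lattice}, Ann. Physics 110 (1978), 440--471.
\bibitem[Po]{Po} H. D. Politzer, \emph{Reliable perturbative results for strong interactions?}, Phys. Rev. Lett. 30 (1973), 1346--1349.
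\bibitem[Uh]{Uh} K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982), 31--42.
\end{thebibliography}

\end{document}
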